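# Heights on modular curves and isogenies of elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

*Abstract.* We prove an effective inequality of Vojta type for Néron–Tate heights on $X_1(p)$, uniform in $p$ and valid for algebraic points of any degree. We apply it to extend Mazur's isogeny theorem to elliptic curves without complex multiplication over an arbitrary number field.

*Mathematics Subject Classification:* 11G05, 11G18, 11G50, 14G40.

## 1. Introduction

Let $K$ be a finite Galois extension of $\mathbf Q$, and let $E$ be an elliptic curve over $K$ with a $K$-rational subgroup of prime order $p$. The absolute Galois group $\mathrm{Gal}_K$ acts on this subgroup through a character $\lambda$. For $K=\mathbf Q$, Mazur [17] proved that $p\le163$. In general, Momose [18] showed that if $p$ is large with respect to $K$, then one of the following holds. Effective versions are due to David [8, Théorème II] and to Larson and Vaintrob [14].

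(I) We have $p\equiv3\pmod4$, and $\lambda^{12}$ is the sixth power of the cyclotomic character.

(II) The field $K$ contains an imaginary quadratic field $k$ and its Hilbert class field, $p=\mathfrak p\bar{\mathfrak p}$ splits in $k$, and $\lambda^{12}=\lambda_0^{12}$. Here $\lambda_0$ gives the action on $E_0[\mathfrak p]$, for an elliptic curve $E_0$ with complex multiplication (CM) by $\mathcal O_k$.

Case (I) is a problem about the distribution of primes. Case (II) occurs for infinitely many $p$, with $E=E_0$. Momose expected that for large $p$ it occurs only for CM curves. This has been the obstacle to extending Mazur's theorem, already for $K=\mathbf Q(i)$. The usual methods need a quotient of rank zero of a modular Jacobian, whereas here the relevant $L$-functions all have sign $-1$.

Bounds on Green functions of modular curves, such as those of Bruin [7], are made so that Arakelov theory can bound heights uniformly in the level. Parent [20] applied Arakelov theory in this way to quadratic points of $X_0(p)$, again through a quotient of rank zero. We obtain a height bound in rank one, and it is strong enough to settle case (II).

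**Theorem 1.1.** *There is an effectively computable number $C(K)$ such that if (II) holds and $p>C(K)$, then $E$ has complex multiplication.*

Case (I) is excluded by the zero-free half-plane for Hecke $L$-functions in Liu's recent preprint [16]. This gives the following.

**Theorem 1.2.** *For every number field $K$ there is an effectively computable number $C(K)$ such that no elliptic curve over $K$ without complex multiplication has a $K$-rational isogeny of prime degree $p>C(K)$.*

We use [16] only for the primes $p\equiv3\pmod4$ in Theorem 1.2. Both theorems rest on Theorem 2.1, which concerns points of $X_1(p)$ of unrestricted degree.

The proof runs as follows. The curves $E$ and $E_0$ give points $P$ and $y$ of $X_1(p)$ on which Galois acts in essentially the same way. By Kolyvagin's method, many Hecke components of $P$, or of a twisted trace of $P$, are proportional to those of $y$. Vojta's inequality [23] forbids such proportionality when both points have large height. Our point $y$ has small height, but the diamond operators turn $(y,P)$ into $(p-1)/2$ pairs, and this is enough to give $h(j(E))<p^{1.48}$. A determinant of theta functions on $E_0\times E^2$ gives $h(j(E))\gg p^{1.49}$.

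Strengthening a small auxiliary point by a group action is the idea of Bombieri's equivariant Thue–Siegel principle [5]. Playing an upper height bound against a lower one is the strategy of Bilu and Parent [4]. Garcia-Fritz and Pasten [11] also obtain effective height bounds from automorphisms, in a different way.

*Remark.* Ţurcaş [22] deduces an ineffective form of Theorem 1.2, uniform in $[K:\mathbf Q]$, from the Bombieri–Lang conjecture. He reports [22, §1.4] that on 7 December 2026 Alpöge announced joint proofs of Vojta's conjecture and of a bound $O([K:\mathbf Q]^4)$ in Serre's uniformity question, with an archive containing the statements but not the proofs. That bound would contain Theorem 1.2. It does not cover Theorem 2.1, and nothing below depends on the announcement. Our constant $C(K)$ depends on $K$ and not only on its degree.

## 2. Notation and statement of results

Throughout, $p$ is a sufficiently large prime and $\varepsilon>0$ is arbitrary. Implied constants are effective. They may depend on $\varepsilon$, on $k$ when a CM point is involved, and on $K$ in Section 7.

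### 2.1. Heights

Heights are absolute and logarithmic. A sum $\sum_v$ runs over the places of a sufficiently large number field $F$, with weights $[F_v:\mathbf Q_v]/[F:\mathbf Q]$.

We use adelic line bundles [24] with real coefficients, written additively. We write $L(x)$ for the height of $x$ with respect to $L$, extended linearly to divisors on a curve, and $L+c$ for the bundle obtained by rescaling the archimedean metrics so that all heights increase by $c$. On a curve, a product of two bundles is an arithmetic intersection number. On a surface, a product of three is arithmetic and a product of two is geometric.

### 2.2. The modular curve

Let $X=X_1(p)$ over $\mathbf Q$. Its non-cuspidal points are pairs $(E,R)$ with $R\in E$ of order $p$. Such a point is *non-CM* if $E$ has no complex multiplication. The genus, the degree of $j$ and the number of diamond operators $\langle\delta\rangle\colon(E,R)\mapsto(E,\delta R)$ are
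$$g=\frac{(p-5)(p-7)}{24},\qquad \iota=\frac{p^2-1}2,\qquad N=\frac{p-1}2.$$
We write $h(x)$ for the Weil height of $j(x)$.

Let $J$ be the Jacobian of $X$, and put $V=J(\bar{\mathbf Q})\otimes\mathbf C$. We identify a point $x$ with the class of $x-(\text{cusp})$ in $V$; by Manin–Drinfeld, the choice of cusp is irrelevant. Let $\langle\ ,\ \rangle$ be the Hermitian extension of the Néron–Tate pairing, normalised as minus the arithmetic intersection pairing, and put $\|x\|^2=\langle x,x\rangle$.

There is an orthogonal decomposition $V=\bigoplus V_f$, $x=\sum x_f$, over the newforms $f$ of weight 2 and level $p$. None of these forms has CM. Let $\chi_f$ be the character of $f$, and let $\mathcal F$ be the set of $f$ with $\chi_f^2\ne1$.

Let $\mathbf T\subset\operatorname{End}(J)\otimes\mathbf R$ be the factor of the Hecke algebra corresponding to $\mathcal F$. It consists of the families $(t_f)_{f\in\mathcal F}$ with $t_{\bar f}=\bar t_f$. If $e$ is its unit, then $1-e$ is the average of the operators $\langle\delta^2\rangle$.

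On $\operatorname{End}(J_{\bar{\mathbf Q}})\otimes\mathbf R$ we use the inner product $(u,u')=\frac12\operatorname{tr}(uu'^\dagger\mid H_1)$, where $\dagger$ is the Rosati involution, and we put $|u|^2=(u,u)$. On $\mathbf T$ it equals $\sum_f u_f\bar u'_f$.

### 2.3. Hecke curves

A curve $C\subset X\times X$ defines a correspondence $x\mapsto C(x)$ and an endomorphism $u_C$ of $J$. For $m$ prime to $p$ and $\delta\in\mathbf F_p^\times$, the *Hecke curve* $C_{m,\delta}$ is the correspondence
$$(E,R)\longmapsto\sum_{Z\subset E\text{ cyclic of order }m}(E/Z,\delta R).$$
It is irreducible, of degree $n_C=m\prod_{\ell\mid m}(1+1/\ell)$ over each factor. Its eigenvalues satisfy $u_{C,f}\ll n_C^{1/2+\varepsilon}$, and $|u_{C,f}|\le2\sqrt m$ if $m$ is prime.

A pair $(P,P')$ of non-CM points lies on at most one Hecke curve $C$. We put $\varphi_f(P,P')=\bar u_{C,f}/n_C$ if there is such a curve, and $\varphi_f(P,P')=0$ otherwise. In particular, $\varphi_f(P,P)=1$.

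### 2.4. The main result

Let $k$ be an imaginary quadratic field in which $p=\mathfrak p\bar{\mathfrak p}$ splits. A *CM point of type $(k,\mathfrak p)$* is a point $y=(E_0,R_0)$ with $\operatorname{End}E_0=\mathcal O_k$ and $R_0\in E_0[\mathfrak p]$.

**Theorem 2.1.** *Let $P\in X(\bar{\mathbf Q})$ be a non-CM point, of any degree, with $H=h(P)\ge p^{1.48}$.*

*(a) For every non-CM point $P'$ with $h(P')=H$, we have*
$$\sum_{f\in\mathcal F}\Bigl|\langle P_f,P'_f\rangle-\frac H{6g}\varphi_f(P,P')\Bigr|\ll p^{-0.04}H.$$

*(b) If $p$ is large with respect to $k$, then every CM point $y$ of type $(k,\mathfrak p)$ satisfies*
$$\sum_{f\in\mathcal F}|\langle y_f,P_f\rangle|^2\le p^{-2.002}H.$$

Part (a) says in particular that the height of $P$ is spread evenly over the newforms. Part (b) saves a power of $p$ over the value $p^{-2+o(1)}H$ that proportional components would give.

## 3. Tools

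### 3.1. Green functions

Let $\xi=\iota^{-1}j^*\mathcal O(1)$, where $\mathcal O(1)$ has the metrics defining the Weil height. Then $\xi$ is nef of degree 1, with $\xi^2=0$ and $\xi(x)=h(x)/\iota$. Its curvature $\mu_v$ is a probability measure supported on $|j|_v=1$.

Let $G_v(x,z)$ be the symmetric Green function for $\mu_v$, with singularity $-\log|x-z|_v$ and $\int G_v(x,\cdot)\mu_v=0$; see [26] for finite $v$. The theorem of Faltings and Hriljac gives
$$\langle x,z\rangle=\xi(x)+\xi(z)-\sum_vG_v(x,z)\qquad(x\ne z).\tag{3.1}$$

**Lemma 3.1.** *If $v\nmid p\infty$, then $G_v\ge0$, and $G_v$ is the local intersection number on the smooth model of $X$. If $v\mid p$, then $G_v\ge-O(p^{-1}\log p)$, and $G_v(x,z)\ll p^{-1}\log p$ for $z$ on the reduction graph. If $v\mid\infty$, then $G_v\ge-O(p^{-2}\log p)$. In particular,*
$$\langle x,z\rangle\le\xi(x)+\xi(z)+O(p^{-1}\log p)\qquad(x\ne z).\tag{3.2}$$

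*Proof.* For $v\nmid p\infty$, the measure $\mu_v$ is the point mass at the generic point of the special fibre, which gives the first claim.

Over $\mathbf Z_p[\zeta_p]$, the curve has a regular semistable model with two components meeting at the supersingular points [9]. The reduction graph therefore has diameter $O(p^{-1}\log p)$, and it supports $\mu_v$. The function $G_v$ is the Green function of this graph plus a non-negative term that vanishes if one of the points is on the graph. This gives the second claim.

Let $v\mid\infty$. Outside the support of $\mu_v$, the function $G_v$ is superharmonic in each variable, so we may assume $|j(x)|=|j(z)|=1$. With $k_s$ the hyperbolic heat kernel, the hyperbolic Green function is
$$G^{\rm hyp}(x,z)=2\pi\int_0^\infty\bigl(k_s(x,z)-1/\mathrm{vol}\bigr)\,ds.$$
Its sum over a fibre of $j$ is the corresponding function for $\mathrm{SL}_2(\mathbf Z)$. Its averages against $\mu_v$ are therefore $O(1/\iota)$, and $G_v=G^{\rm hyp}+O(1/\iota)$ at our points.

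Comparison with $\mathrm{SL}_2(\mathbf Z)$ also gives $k_1(x,x),k_1(z,z)\ll1$. Selberg's eigenvalue bound then gives $k_s(x,z)-1/\mathrm{vol}\ll e^{-3s/16}$ for $s\ge1$. We use this for $s\ge11\log p$, and $k_s\ge0$ for smaller $s$. ∎

### 3.2. Line bundles attached to endomorphisms

For an endomorphism $u$, let $\mathcal P_u$ on $X\times X$ and $Q_u$ on $X$ be the pull-backs of the canonically metrised bundles with heights $\langle ux,z\rangle$ and $\|ux\|^2$. Then $Q_u$ is nef of degree $2|u|^2$. We put $Q=Q_1$.

At a finite place, the image of an open disc in $X$ misses the reduction graph. It thus maps into one residue class of the Néron model of $J$, where canonical metrics are constant multiples of model metrics. Hence the curvature of $Q_u$ is supported on the reduction graph, and $\mathcal P_u$ and $Q_u$ have frames of constant norm on products of discs.

At an infinite place, the curvature of $Q_t$, for $t\in\mathbf T$ or $t=1$, is $2\sum_f|t_f|^2\mu_f$. Here $\mu_f$ is the probability measure proportional to $|f|^2dx\,dy$. The sum of all the $\mu_f$ is $F_\Gamma\mu_{\rm hyp}$, with $F_\Gamma$ as in [7], and
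$$F_\Gamma\ll1.\tag{3.3}$$
Indeed, outside the standard cusp discs $\{y_{\mathfrak c}>1\}$ the injectivity radius is bounded below, so [7, Proposition 4.1] applies. Inside these discs we use [7, Lemma 4.2].

**Lemma 3.2.** *For $t\in\mathbf T$ or $t=1$, we have $\xi\cdot Q_t\ll p^{-2+\varepsilon}|t|^2$. For every non-CM point $x$, we have*
$$\|x\|^2=h(x)/6+O\bigl(h(x)/p+p\log p\bigr)\quad\text{and}\quad\|(1-e)x\|^2\ll h(x)/p+\log p.$$

*Proof.* The cusps have height zero for $Q_t$, and $|j|_v\le1$ on the reduction graphs. Hence
$$\xi\cdot Q_t=\frac2\iota\sum_f|t_f|^2\int\log^+|j|\,\mu_f.$$
We evaluate the integral on $X_0(p)$, using the Fourier expansions at its two cusps. With $\|f\|$ the Petersson norm on $X_0(p)$, we obtain
$$\int\log^+|j|\,\mu_f\ll1+\frac p{\|f\|^2}\sum_n|a_n(f)|^2\int_{1/p}^\infty ye^{-4\pi ny}dy\ll p^\varepsilon,$$
since $\|f\|^2\gg p^{1-\varepsilon}$ by [12]. This proves the first claim.

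The underlying class of $Q$ is $K_X+2\xi$, which is supported on the cusps. Intersecting $Q$ with the arithmetic divisor $(x,G_v(x,\cdot))-\xi$ therefore gives
$$\|x\|^2=2g\,\xi(x)+\xi\cdot Q-\sum_v\int G_v(x,\cdot)\,c_1(Q)_v.$$
By Lemma 3.1, the finite places contribute $O(p\log p)$, and each archimedean integral is at least $-O(\log p)$.

For an upper bound on the archimedean integrals, we add $O(p^{-2}\log p)$ to make $G_v$ non-negative, apply (3.3), and push forward by $j$. The sum of $G_v(x,\cdot)$ over the fibre above $w$ is
$$\log^+|j(x)|+\log^+|w|-\log|j(x)-w|.$$
Each integral is thus $O(\log p+\log(1+\log^+|j(x)|_v))$. Since $2g/\iota=1/6+O(1/p)$, the second claim follows. The third follows by applying (3.2) to the distinct points $\langle\delta^2\rangle x$. ∎

Write $\xi_i=\mathrm{pr}_i^*\xi$, and put
$$L(a,b,t)=a\xi_1+b\xi_2+\mathcal P_t\qquad(a,b>0,\ t\in\mathbf T).$$
All triple products containing $\xi_i^2$ vanish. On a fibre $\{x\}\times X$, we have $\xi_2\cdot\mathcal P_t=0$ and $\mathcal P_t^2=-\|tx\|^2$. The projection formula gives $\xi_1\xi_2\mathcal P_t=0$ and $\xi_1\mathcal P_t^2=-\xi\cdot Q_t$, and the same holds for the other projection. Hence
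$$L(a,b,t)^3=\mathcal P_t^3-3(a+b)\,\xi\cdot Q_t.\tag{3.4}$$

### 3.3. Discs

**Lemma 3.3.** *There is an absolute constant $c_1$ with the following property. At each non-cuspidal $x\in X(\bar{\mathbf Q})$, there are an algebraic local parameter $w$ and radii $r_v\le1$, almost all equal to 1, with*
$$\sum_v\log(1/r_v)\le\kappa(x):=c_1\bigl(h(x)+\log p\bigr),$$
*such that the inverse of $w$ extends analytically to the disc $|w|_v<r_v$. For finite $v$, the function $\log^+|j|_v$ is constant on this disc. For infinite $v$, it varies by at most 1, and the disc lifts to a set of hyperbolic diameter at most $1/p$.*

*Proof.* Write $x=(E,R)$, and choose a short Weierstrass equation with coefficients $A,B$ of height $O(h(x)+1)$ and discriminant $\Delta$. Deform it by replacing $A$ with $A+w$ if $B\ne0$, and $B$ with $B+w$ otherwise. This direction is transverse to the scaling orbit and $Y_1(p)$ is a fine moduli space, so $w$ is an étale local parameter. For a large absolute constant $c$, put
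$$r_v=\left(\frac{\min(|6p|_v,|6p|_v^{-1})\,\min(1,|\Delta|_v)}{\max(1,|A|_v,|B|_v)}\right)^{c}.$$
These radii satisfy the stated bound. For infinite $v$, the family is smooth on a disc $p^2$ times larger, and the Schwarz–Pick lemma applies.

Let $v$ be finite. If $|j(x)|_v>1$, then $|j(w)/j(0)-1|_v<|p|_v^2$ on the disc. The Tate parameter then has an analytic $p$-th root, so $R$ extends.

If $|j(x)|_v\le1$, we pass to a good model of $E$, using a change of variables whose scale factor has absolute value $|\Delta|_v^{1/12}$. On each closed subdisc, the family is then constant modulo an element $\pi$ with $|\pi|_v<|p|_v^2$. By smoothness, $R$ extends to a section $\tilde R$ that is constant modulo $\pi$. The section $p\tilde R$ lies in the formal group and vanishes modulo $\pi$, so it can be divided by $p$ there by Newton's method. Subtracting the result from $\tilde R$ gives the required section of order $p$. ∎

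### 3.4. Curves on $X\times X$

**Lemma 3.4.** *If $C,C'$ are Hecke curves with $n_Cn_{C'}<p$, then*
$$(eu_C,eu_{C'})=g\,n_C\,\mathbf 1_{C=C'}+O(p\,n_C^2n_{C'}^2).$$

*Proof.* For $m<p$, the Eichler–Selberg formula gives the trace of $T_m$ on $S_2(p,\chi)$ as $\mathbf 1_{m=\square}\,\chi(\sqrt m)(p+1)/12+O(m^2)$. Summing over $\chi$ and passing to cyclic isogenies by Möbius inversion proves the claim when $C'$ is the diagonal.

In general, the composite of $C$ with the transpose of $C'$ is a sum of Hecke curves of total degree $n_Cn_{C'}$. It contains the diagonal $n_C\mathbf 1_{C=C'}$ times. ∎

The next proof uses gonality to pass from commuting endomorphisms to commuting correspondences, as is done for automorphisms in [3].

**Lemma 3.5.** *Let $C\subset X\times X$ be an irreducible curve over $\bar{\mathbf Q}$ of degree $d_1<p$ over the first factor. Then either $C$ is a Hecke curve, or $(t,u_C)=0$ for all $t\in\mathbf T$.*

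*Proof.* We may assume that $C$ is not a fibre. Let $A=T_2^\dagger T_2$, a correspondence of degree 9.

We first note that $A$ commutes with $u_C$. The Galois representations of our newforms stay irreducible on open subgroups, since the forms have no CM. So $u_C$ can link $f$ and $f'$ only if their representations are twists of each other. The eigenvalue $a_2(f)^2/\chi_f(2)$ of $A$ is invariant under such twists.

It follows that the divisors $C(A(x))-A(C(x))$ are linearly equivalent for all $x$. The difference of two of them has positive part of degree at most $18d_1$. This is less than the gonality of $X$, which is at least $7\iota/800$ by [1]. So these divisors are all equal. Since $C\circ A$ and $A\circ C$ contain no fibres, we obtain $C\circ A=A\circ C$.

Thus $C$ commutes with the Hecke curves $B_r=C_{4^r,2^{-r}}$, which are polynomials in $A$. Let $x$ be a point with CM by a maximal order in which 2 splits. Then $x\in B_r(x)$ for infinitely many $r$, and for these $C(x)\le B_r(C(x))$. Each non-cuspidal point of $C(x)$ is therefore related to some point of $C(x)$ by cyclic isogenies of two different degrees, and so has CM. By André's theorem [2], $C$ is the image of $\tau\mapsto(\tau,\gamma\tau)$ for some $\gamma\in\mathrm{GL}_2^+(\mathbf Q)$.

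With $\Gamma=\Gamma_1(p)$, the degree $d_1$ is the index of $\Gamma\cap\pm\gamma^{-1}\Gamma\gamma$ in $\Gamma$. The closure of $\Gamma$ in $\mathrm{SL}_2(\mathbf Z_p)$ is a pro-$p$ group, so $d_1<p$ forces $\gamma$ to normalise it. Its normaliser is generated by the Iwahori subgroup and the Atkin–Lehner matrix. Hence $C$ is a Hecke curve, or a Hecke curve composed with an Atkin–Lehner involution. In the second case, $u_C$ maps the $\chi$-part of $H_1$ to the $\bar\chi$-part, and is orthogonal to $\mathbf T$. ∎

**Definition.** A triple $(a,b,t)$ with $t\in\mathbf T$ is *admissible* if $|t|^2\le g$, $a\ge p^{1.6}$, $ab\ge64g$, and
$$(t,u_C)\ge-an_C/4\quad\text{for every Hecke curve }C\text{ with }n_C\le64(g/a)^2.$$

**Lemma 3.6.** *If $(a,b,t)$ is admissible, then $L(a/2,b/2,t)$ is geometrically nef.*

*Proof.* Let $C$ be an irreducible curve, not a fibre, of degrees $d_1,d_2$ over the two factors. Numerically $C\equiv d_2\xi_1+d_1\xi_2-\mathcal P_{u_C}$, so
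$$C^2=2d_1d_2-2|u_C|^2,\qquad L(a/2,b/2,t)\cdot C=\tfrac12(ad_1+bd_2)+2(t,u_C).$$
If $d_1\le64(g/a)^2$, then $d_1<p$, and Lemma 3.5 and the definition apply.

Otherwise, adjunction and the Riemann–Hurwitz formula for the second projection give $C^2\ge-(2g-2)d_1$. Hence $|u_C|^2\le d_1d_2+gd_1$, and
$$2|(t,u_C)|\le2\sqrt{gd_1d_2}+2g\sqrt{d_1}\le\tfrac18(ad_1+bd_2)+\tfrac14ad_1.\qquad∎$$

### 3.5. Arithmetic volumes

Let $L$ be a geometrically ample adelic $\mathbf Q$-line bundle on $X\times X$. Let $W_n^\tau$ be the span of the sections of $nL$ with supremum norm at most 1 at the finite places and at most $e^{-n\tau}$ at the infinite places. Put $\operatorname{vol}W^\tau=\limsup2\dim W_n^\tau/n^2$. By [6], the arithmetic volume satisfies
$$\widehat{\operatorname{vol}}(L+c)=3\int_{-c}^\infty\operatorname{vol}W^\tau\,d\tau.\tag{3.5}$$

We also use two results from [24, §5.2]. The first is Yuan's inequality $\widehat{\operatorname{vol}}(A-B)\ge A^3-3A^2B$ for nef $A$ and $B$. The second is Fujita approximation: after a birational pull-back, a big bundle $M$ can be written as $A+Z$, with $A$ nef, $Z$ effective, and $A^3$ arbitrarily close to $\widehat{\operatorname{vol}}M$.

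**Lemma 3.7.** *Suppose that $L+B$ is nef, where $B=\mathrm{pr}_2^*B_0$ and $B_0$ is nef of positive degree. Then $\widehat{\operatorname{vol}}(L+c)\ge L^3+3cL^2$ for all large $c$.*

*Proof.* Put $M_s=L+c+(1-s)B$ for $0\le s\le1$. Take $c\ge B_0^2/\deg B_0$ so large that all $M_s$ are big.

Let $M_s=A+Z$ be a Fujita approximation, and let $z\ge0$ be the degree of $Z$ on the generic fibre of $\mathrm{pr}_2$. Then
$$M_s^2B-A^2B=Z\cdot A\cdot B+Z\cdot(L+B)\cdot B+z\,(c\deg B_0-sB_0^2)\ge0.$$
For $s'>s$, Yuan's inequality applied to $A-(s'-s)B$ now gives
$$\widehat{\operatorname{vol}}M_{s'}\ge\widehat{\operatorname{vol}}M_s-3(s'-s)M_s^2B.$$
Summing over fine partitions of $[0,1]$, we find $\widehat{\operatorname{vol}}M_1\ge M_0^3-3\int_0^1M_s^2B\,ds=M_1^3$. ∎

## 4. An equivariant Vojta inequality

**Proposition 4.1.** *There is an absolute constant $c_2$ with the following property. Let $(a,b,t)$ be admissible, and put $L=L(a,b,t)$. Then $L^3\le0$. Moreover, let $x$ be a non-cuspidal point and $z$ a non-CM point, and let $\Lambda$ satisfy*
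$$c_2\Bigl(1+\frac{a+b}\iota\Bigr)\le\Lambda\le\frac12\min\Bigl(a\kappa(x),\frac{b\kappa(z)}N\Bigr)\quad\text{and}\quad L(x,z)\le-4\Lambda.$$
*Then*
$$-L^3\ge\frac{3N\Lambda^3}{\kappa(x)\kappa(z)}.$$

*Proof.* Put $r_1=\Lambda/\kappa(x)$ and $r_2=\Lambda/\kappa(z)$. We work with $L'=L+\rho\,\mathrm{pr}_1^*Q$ for a small rational $\rho>0$. We increase $a$ and $b$ slightly, move $t$ by a much smaller amount, and decrease $r_1$ and $r_2$ slightly. In this way all these data become rational, while the conclusion of Lemma 3.6 and the inequality $L'(x,z)\le-3\Lambda$ hold. Let $W^\tau$ be defined with respect to $L'$.

*Step 1: a lower bound for the volume.* The bundle $\rho\,\mathrm{pr}_1^*Q+\mathcal P_t+(4\rho)^{-1}\mathrm{pr}_2^*Q_t$ is nef, because it comes from the quadratic form $\rho\|x+t^\dagger z/2\rho\|^2$. Lemma 3.7 and (3.5) give, for large $c$,
$$L'^3+3cL'^2\le3\int_{-c}^\infty\operatorname{vol}W^\tau\,d\tau.\tag{4.1}$$

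*Step 2: there are no very small sections.* Let $\zeta,\zeta'$ be roots of unity. The fibres of $j$ have class zero in $V$, so the average of $L$ over $j^{-1}(\zeta)\times j^{-1}(\zeta')$ is zero. The height $Q$ is bounded on these fibres. Thus $L'\le\tau_0$ on a Zariski dense set of points, where $\tau_0\ge0$ tends to zero with $\rho$. It follows that $W^\tau=0$ for $\tau>\tau_0$. Since $\operatorname{vol}W^\tau\le L'^2$, inequality (4.1) already gives $L^3\le0$.

*Step 3: small sections vanish on the orbit of $(x,z)$.* Let $(x_\nu,z_\nu)$, for $1\le\nu\le N$, be the points $(\langle\delta\rangle x,\langle\delta\rangle z)$. The $z_\nu$ are distinct. All these points have the same height for $L'$, since $t$ commutes with the diamond operators.

Around $(x_\nu,z_\nu)$, take the product of the discs of Lemma 3.3. At finite places, $L'$ has a frame of constant norm there. At infinite places, a potential for $\mathcal P_t$ is a constant multiple of $\operatorname{Re}\sum_ft_fI_f(w_1)\overline{I_f(w_2)}$, where $I_f$ is the integral from the centre of the disc of the differential of norm 1 attached to $f$. By (3.3) we have $\sum|I_f|^2\ll p^{-2}$, and $|t_f|\le p$. The bundle $Q$ is treated in the same way. So $L'$ has a frame whose logarithmic norm varies by at most $\Lambda$, provided $c_2$ is large enough.

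Let $\tau\ge-\Lambda$, and let $s$ be one of the sections spanning $W_n^\tau$. Let $(i_1,i_2)$ be minimal, for the product order, among the exponents in its Taylor expansion. The corresponding coefficient is a non-zero algebraic element of the fibre of $nL'$. Cauchy's inequality at every place gives
$$nL'(x,z)\ge n\tau-n\Lambda-i_1\kappa(x)-i_2\kappa(z).$$
Hence every exponent of every element of $W_n^\tau$ satisfies
$$i_1/r_1+i_2/r_2\ge n.\tag{4.2}$$

*Step 4: the cost of this vanishing.* Take the weighted blow-up at the $N$ points. Let $Z$ be the exceptional $\mathbf Q$-divisor defined by the ideals $(w_1^{r_1},w_2^{r_2})$, so that $Z^2=-Nr_1r_2$. By (4.2), $W_n^\tau\subset H^0(n(L'-Z))$. Consider the divisors
$$r_2\sum_{\nu'}(X\times z_{\nu'})\qquad\text{and}\qquad r_1(x_\nu\times X)+r_2\sum_{\nu'\ne\nu}(X\times z_{\nu'})\quad(1\le\nu\le N).$$
After pulling back and subtracting $Z$, they are effective and have no common point. Therefore $r_1\xi_1+Nr_2\xi_2-Z$ is geometrically nef.

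Since $r_1\le a/2$ and $Nr_2\le b/2$, Lemma 3.6 shows that $L'-Z$ is geometrically nef. Thus
$$\operatorname{vol}W^\tau\le(L'-Z)^2=L'^2-Nr_1r_2\qquad(\tau\ge-\Lambda).$$
Now (4.1) gives $L'^3\le3\tau_0L'^2-3\Lambda Nr_1r_2$. We let $\rho$ and the perturbations tend to zero. ∎

**Corollary 4.2.** *If $(a,b,t)$ is admissible, then $-L(a,b,t)^3\ll p^\varepsilon(a+b+g)$. If $(a,b,-t)$ is also admissible, then $-L(a,b,t)^3\ll p^\varepsilon(a+b)$.*

*Proof.* By Lemma 3.2, $\xi\cdot Q_t\ll p^\varepsilon$. If $(a',b',-t)$ is admissible, then $L(a',b',-t)^3\le0$, and (3.4) gives $-\mathcal P_t^3\le3(a'+b')\,\xi\cdot Q_t$. We may always take $a'=b'=9g$, and in the second case we may take $(a',b')=(a,b)$. Now apply (3.4) again. ∎

## 5. Bounds on intersections with CM points

To verify admissibility, we need to know that a non-CM point is not too close to the Hecke translates of a CM point. We prove this with an interpolation determinant, in the manner of Laurent [15].

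**Proposition 5.1.** *There is a constant $c_3>0$, depending only on $k$, with the following property. Let $y$ be a CM point of type $(k,\mathfrak p)$, let $P$ be a non-CM point, and let $C$ be a Hecke curve. Let $M\ge p$ be a multiple of 12 with $n_CM^2\le c_3p^3$. Then*
$$-\langle u_Cy,P\rangle\le O\Bigl(\frac{n_C}M\Bigl(h(P)+\Bigl(p+\frac{M^3}{p^3}\Bigr)\log p\Bigr)\Bigr).$$

*Proof.* Write $y=(E_0,R_0)$, $C=C_{m,\delta}$ and $\mathcal O_k=\mathbf Z[\omega]$. Let $\omega$ act on $E_0[\mathfrak p]$ by $r\in\mathbf F_p$. It acts on $E_0[\bar{\mathfrak p}]$ by a different scalar. Put $D=M^3$ and $T=\lceil cM^3/p^3\rceil$, where $c$ is a large absolute constant.

*Step 1: a finite subgroup.* Let $E_\tau=\mathbf C/(\mathbf Z+\mathbf Z\tau)$, $R=1/p$ and $R'=\tau/p$. Choose $R_0'\in E_0[\bar{\mathfrak p}]$ so that $(R_0,R_0')$ and $(R,R')$ have the same Weil pairing. Define $\alpha\colon E_\tau[p]\to E_0[p]$ by $\alpha R=\delta mR_0$ and $\alpha R'=\delta^{-1}R_0'$, and put
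$$\Sigma=\{(\alpha z_1+\omega\alpha z_2,\ z_1,\ z_2)\mid z_1,z_2\in E_\tau[p],\ z_1+rz_2\in\langle R\rangle\}\subset E_0\times E_\tau^2.$$
This group has order $p^3$, and in lattice coordinates it does not depend on $\tau$.

Suppose that $(E_\tau,R)\in C(y)$. Then there is an isogeny $\phi\colon E_\tau\to E_0$ of degree $m$ with $\phi R=\delta mR_0$. By the Weil pairing, the map $\phi-\alpha$, which kills $R$, has image in $E_0[\mathfrak p]$. It follows that $\Sigma$ lies on the divisor
$$B_\phi\colon\quad z_0=\phi z_1+\omega\phi z_2.$$

*Step 2: a zero estimate.* Now let $E=E_\tau$ be the curve underlying $P$, and let $\mathcal L=\mathcal O(M[0])^{\boxtimes3}$ on $E_0\times E^2$. We claim that no non-zero section of $\mathcal L$ vanishes to order $T$ in the direction of $E_0$ at every point of $\Sigma$.

Otherwise, Philippon's zero estimate [21, Théorème 2.1] gives a proper abelian subvariety $B$ with
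$$T^{s}\cdot\#\bigl((\Sigma+B)/B\bigr)\cdot\deg_{\mathcal L}B\ll M^3,\tag{5.1}$$
where $s=0$ if $B\supset E_0$ and $s=1$ otherwise. The choice of $c$ excludes $B=0$.

Since $E$ has no CM, $B$ is the product of $0$ or $E_0$ with $0$, $E^2$ or a curve $E_{a,b}=\{(az,bz)\}$, where $a,b$ are coprime integers. If $a+rb\equiv0\pmod p$, then $a+b\omega\in\mathfrak p$, so $a^2+b^2\gg p$. The definition of $\Sigma$ gives the following table.

| $B$ | $\#((\Sigma+B)/B)$ | $\deg_{\mathcal L}B$, up to a constant |
|---|---|---|
| $E_0\times0$ | $p^3$ | $M$ |
| $0\times E_{a,b}$ | $p^3$, or $p^2$ if $a+rb\equiv0$ | $M(a^2+b^2)$ |
| $0\times E^2$ | $p^2$ | $M^2$ |
| $E_0\times E_{a,b}$ | $p^2$, or $p$ if $a+rb\equiv0$ | $M^2(a^2+b^2)$ |

The left side of (5.1) is thus $\gg\min(p^3M,p^2M^2)$. For $c_3$ small, this is a contradiction.

*Step 3: theta functions.* Write $\mathbf e(z)=\exp(2\pi iz)$. A basis of the sections of $\mathcal O(M[0])$ on $E_\tau$ is
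$$\theta_b(z,\tau)=\sum_{n\equiv b\ (M)}\mathbf e\bigl(n^2\tau/2M+nz\bigr),\qquad b\in\mathbf Z/M.$$
For $\sigma=(s,s')\in p^{-1}\mathbf Z^2$, put
$$\theta_b^\sigma(z,\tau)=\mathbf e\bigl(Ms^2\tau/2+Msz+Mss'/2\bigr)\,\theta_b(z+s\tau+s',\tau).$$
With $\eta$ the Dedekind function and $E_2$ the Eisenstein series of weight 2, define for $0\le l<T$
$$\Theta_{b,\sigma,l}(\tau)=\eta(\tau)^{-2l-1}(2\pi i)^{-l}\,\partial_z^l\Bigl[\exp\bigl(\pi^2ME_2(\tau)z^2/6\bigr)\theta_b^\sigma(z,\tau)\Bigr]_{z=0}.$$

These are modular functions of level $p^{O(1)}$, holomorphic on the upper half-plane. Their $q$-expansions have order at least $-(2l+1)/24$, and become integral after multiplication by $(24p)^l$. On the standard fundamental domain they are bounded by $p^{O(l+1)}\max(1,|j|)^{(2l+1)/24}$.

The Galois action on $q$-expansions permutes these functions up to roots of unity. An element of $\mathrm{SL}_2(\mathbf Z)$ permutes the $\sigma$ and, up to roots of unity, acts on the index $b$ by a matrix of the Weil representation. Such a matrix is unitary, and $M$ times it is integral.

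Consequently all conjugates of $\Theta_{b,\sigma,l}$ over $\mathbf Q(j)$ satisfy bounds of the same kind. In particular, the $i$-th coefficient of the characteristic polynomial of $M(24p)^l\Theta_{b,\sigma,l}$ lies in $\mathbf Z[j]$ and has degree at most $i(2l+1)/24$. At every algebraic point and every place, we therefore have
$$|\Theta_{b,\sigma,l}|_v\le c_v^{\,l+1}\max(1,|j|_v)^{(2l+1)/24},\qquad\text{where }c_v\ge1,\ \ \sum_v\log c_v\ll\log p.\tag{5.2}$$

*Step 4: the determinant.* Write $E_0=E_{\tau_0}$, and fix lattice coordinates for the points of $\Sigma$. Consider the matrix with entries
$$\Theta_{b_0,\sigma_0,l}(\tau_0)\,\Theta_{b_1,\sigma_1,0}(\tau)\,\Theta_{b_2,\sigma_2,0}(\tau).$$
Its rows are indexed by $(b_0,b_1,b_2)\in(\mathbf Z/M)^3$, and its columns by $(\sigma_0,\sigma_1,\sigma_2)\in\Sigma$ and $l<T$. By Step 2, some $D\times D$ minor $\Psi(\tau)$ is non-zero at a point above $P$.

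Let $\tau_1$ be any point above $C(y)$. Relative to the product polarisation, the Hermitian form of $B_\phi$ has rank one and eigenvalue $\beta=1+m+m|\omega|^2$. Put $o=\lfloor M/2\beta\rfloor$. Then
$$h^0(\mathcal L-oB_\phi)=M^2(M-o\beta)\ge D/2,$$
and $o\ge2T$ if $c_3$ is small. After constant row operations, $D/2$ of the rows come from theta functions that vanish to order $o$ along $B_\phi$ when $\tau=\tau_1$.

By the heat equation $4\pi iM\,\partial_\tau\theta_b=\partial_z^2\theta_b$, the $i$-th $\tau$-derivative of an entry in such a row is a combination of $z$-derivatives of order at most $l+2i$, taken at a point of $\Sigma\subset B_\phi$. These rows therefore vanish to order at least $o/4$ at $\tau_1$. Hence $\Psi$ vanishes at $\tau_1$ to order at least
$$\mu=Do/8\gg DM/n_C.$$

*Step 5: heights.* For some $i\ge1$, the trace $\Phi$ of $\Psi^i$ down to $X$ is non-zero at $P$. The divisor $C(y)$ is reduced, because two isogenies of degree $m<p/4$ that agree on $R_0$ are equal. Hence
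$$\operatorname{div}\Phi+\frac{iD}{12}\,j^*(\infty)=i\mu\,C(y)+Z,$$
where $Z$ is effective, $\deg Z\le iD\iota/12$ and $P\notin Z$. Since $\xi^2=0$, the bound (5.2) gives
$$\xi(Z)\le\sum_v\int\log|\Phi|_v\,\mu_v\ll iDT\log p.$$
The class of $Z$ in $V$ is $-i\mu\,u_Cy$. By (3.2),
$$-i\mu\langle u_Cy,P\rangle=\langle Z,P\rangle\le O\bigl(iD\,(h(P)+p\log p+T\log p)\bigr).$$
Dividing by $i\mu$ proves the proposition. ∎

## 6. Proof of the main result

*Proof of Theorem 2.1(b).* Put $v_f=\langle y_f,P_f\rangle$ and $U^2=\sum_{f\in\mathcal F}|v_f|^2$, and suppose that $U^2>p^{-2.002}H$. Define
$$t_f=-\sqrt g\,\bar v_f/U,\qquad a=p^{0.98}\sqrt H,\qquad b=p^{1.99}/\sqrt H,\qquad\Lambda=p^{-0.002}\sqrt H.$$
Then $t\in\mathbf T$, $|t|^2=g$, and $-\langle ty,P\rangle=\sqrt g\,U\gg p^{-0.001}\sqrt H$.

We check that both $(a,b,t)$ and $(a,b,-t)$ are admissible. We have $a\ge p^{1.72}$ and $ab=p^{2.97}$, so only Hecke curves with $n_C\le p^{0.56}$ need be considered. For these, Proposition 5.1 with $M\asymp p^{1.2}$ bounds $\langle u_Cy,P\rangle$ from below. Inequality (3.2) bounds it from above, since the points of $C(y)$ have $h\ll\log p$. We obtain
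$$\langle u_Cy,P\rangle\ll n_C\,p^{-1.2}H.$$
Since $1-e$ is an average of diamond operators, the same bound holds with $eu_C$ in place of $u_C$. Hence
$$|(t,u_C)|=\frac{\sqrt g}U\,|\langle eu_Cy,P\rangle|\ll n_C\,p^{0.801}\sqrt H,$$
which is less than $an_C/4$.

Put $L=L(a,b,t)$. Since $a\xi(y)+b\xi(P)\ll p^{-0.01}\sqrt H$, we have $L(y,P)\le-4\Lambda$. Moreover $\kappa(y)\asymp\log p$ and $\kappa(P)\asymp H$, so $\Lambda$ satisfies the conditions of Proposition 4.1. That proposition and the second part of Corollary 4.2 give
$$\frac{p^{0.994}\sqrt H}{\log p}\ll-L^3\ll p^{0.98+\varepsilon}\sqrt H.$$
This is false for large $p$. ∎

*Proof of Theorem 2.1(a).* We proceed in three steps.

*Step 1.* Let $\gamma\in\{0.05,\,0.15\}$ and $a=gp^{-\gamma}$. Suppose that $(a,a,t)$ is admissible and that $x,z$ are non-CM points with $h(x),h(z)\in[H/2,2H]$. We claim that
$$\langle tx,z\rangle\ge-O(p^{-\gamma}H).\tag{6.1}$$
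Otherwise Proposition 4.1 applies with $\Lambda=p^{-0.15}H$. Together with the first part of Corollary 4.2, it gives $p^{0.55}H\ll p^{2+\varepsilon}$. This contradicts $H\ge p^{1.48}$.

*Step 2.* By Lemma 3.4, the triple $(a,a,e)$ is admissible for $\gamma=0.15$. Combining (6.1), (3.2) and Lemma 3.2, we find $\langle ex,z\rangle\ll p^{-0.15}H$ whenever $x\ne z$.

Let $\mathcal U$ be the set of Hecke curves with $n_C\le64p^{0.1}$. For $C\in\mathcal U$, the points of $C(P)$ are distinct. Comparison with the Faltings height shows that they have $h=H+O(\log pH)$. Hence
$$\langle eu_CP,P'\rangle=\frac H6\,\mathbf 1_{P'\in C(P)}+O(n_C\,p^{-0.15}H)\qquad(C\in\mathcal U).\tag{6.2}$$

*Step 3.* Take $\gamma=0.05$, and let $t\in\mathbf T$ satisfy $|t_f|\le1$ for all $f$. Let $C_0$ be the curve in $\mathcal U$ through $(P,P')$, if there is one. Consider the operators
$$t'=t+\sum_{C\in\mathcal U}m_C\,eu_C,\qquad m_{C_0}\in\mathbf R,\quad m_C\ge0\ \text{ for }C\ne C_0,$$
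and choose the $m_C$ so as to minimise $|t'|^2+\frac a2\sum_{C\ne C_0}m_Cn_C$. Comparison with $t'=t$ gives
$$|t'|^2\le g\quad\text{and}\quad\sum_{C\ne C_0}m_Cn_C\le2p^{0.05}.$$
Minimality also gives $(t',u_C)\ge-an_C/4$ for all $C\in\mathcal U$, and $(t',u_{C_0})=0$. In particular, $(a,a,t')$ is admissible. By Lemma 3.4, the equation $(t',u_{C_0})=0$ yields
$$m_{C_0}=-\frac{(t,u_{C_0})}{g\,n_{C_0}}+O(p^{-0.6}).$$

We apply (6.1) to $t'$, and (6.2) to each term of $t'-t$. This gives
$$\sum_{f\in\mathcal F}t_f\Bigl(\langle P_f,P'_f\rangle-\frac H{6g}\varphi_f(P,P')\Bigr)\ge-O(p^{-0.04}H).$$
If there is no $C_0$, we have used here that $\varphi_f(P,P')\ll p^{-0.04}$. Finally, we choose $t_f$ so that each term equals minus the absolute value of the expression in brackets. ∎

## 7. Application: isogenies of elliptic curves

### 7.1. Heegner points

Let $k_1$ be the Hilbert class field of $k$. Fix a curve $E_0$ over $k_1$ with CM by $\mathcal O_k$, and let $y=(E_0,R_0)$ be of type $(k,\mathfrak p)$. Then $\sigma y=\langle\lambda_0(\sigma)\rangle y$ for $\sigma\in\mathrm{Gal}_{k_1}$.

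Let $\chi$ be a character of $\mathbf F_p^\times=(\mathcal O_k/\mathfrak p)^\times$ that is trivial on $\mathcal O_k^\times$. By the theory of complex multiplication, $\chi\circ\lambda_0$ extends to a ray class character $\psi$ of $k$ modulo $\mathfrak p$. For $\chi_f=\chi$, let $V_f^\psi$ be the subspace of $V_f$ on which $\mathrm{Gal}_k$ acts by $\psi$. It contains
$$y_{f,\psi}=\sum_{\sigma\in\mathrm{Gal}_k/\mathrm{Gal}_{k_1}}\bar\psi(\sigma)\,\sigma y_f.$$

**Proposition 7.1.** *Suppose that $\chi^2\ne1$. There are $\gg p^{1-\varepsilon}$ newforms $f$ with character $\chi$ such that $\|y_{f,\psi}\|^2\gg p^{-2-\varepsilon}$ and $V_f^\psi=\mathbf C\,y_{f,\psi}$.*

*Proof.* Let $D_k$ and $\chi_k$ be the discriminant and the quadratic character of $k$. Let $L_f(s)$ be the Rankin–Selberg $L$-function of $f$ and the theta series of $\bar\psi$, with centre $1/2$. It is self-dual, of conductor $(pD_k)^2$ and sign $-1$.

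The Gross–Zagier formula of Yuan, Zhang and Zhang [25, Theorem 1.2] expresses $\|y_{f,\psi}\|^2$ as
$$\frac{L_f'(1/2)}{\operatorname{vol}(X)\,L(1,\operatorname{ad}f)}$$
times a positive constant depending on $k$ and a product of normalised local toric integrals. These integrals are 1 at primes not dividing $pD_k$. At $\ell\mid D_k$, the integral is a volume times $1+z$ with $|z|\le2\sqrt\ell/(\ell+1)$. At $p$, the torus is split, $\psi$ is unramified at $\bar{\mathfrak p}$, and the test vector is the newvector. The integral is then the squared modulus of a local $L$-factor at $1/2$, divided by the squared norm of the normalised Whittaker newvector. All these factors are $\asymp1$. Since $L(1,\operatorname{ad}f)\ll p^\varepsilon$, we obtain
$$\|y_{f,\psi}\|^2\gg p^{-2-\varepsilon}L_f'(1/2).$$

Nekovář's form of Kolyvagin's theorem [19, Theorem 3.2] applies to a simple quotient without CM of the Jacobian of a modular curve. It says that if a character sum of a CM point is non-torsion there, then it spans the corresponding eigenspace of the Mordell–Weil group up to finite index. It is stated for trivial central character.

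To reduce to that case, write $\chi=\chi_0^2$, pull back to the modular curve of full level $p$, and twist by $\chi_0^{-1}$ on its set of geometric components. This replaces $f$ by $f\otimes\chi_0^{-1}$ and $\psi$ by a ring class character, and it takes $y_{f,\psi}$ to a combination of character sums of CM points. We conclude that $y_{f,\psi}\ne0$ implies $V_f^\psi=\mathbf C\,y_{f,\psi}$.

It remains to count the $f$ with $L_f'(1/2)\ge1$. Put $\lambda_f(n)=a_n(f)/\sqrt n$. The approximate functional equation gives
$$L_f'(1/2)=2\sum_{d,\mathfrak a}\frac{\chi_k(d)\,\bar\psi(\mathfrak a)\,\lambda_f(\mathrm N\mathfrak a)}{d\sqrt{\mathrm N\mathfrak a}}\,W\Bigl(\frac{d^2\,\mathrm N\mathfrak a}{p|D_k|}\Bigr)+O(p^{-1/2+\varepsilon}),$$
where $d\ge1$ and the ideals $\mathfrak a$ are prime to $p$. Here $W(x)=\frac1{2\pi i}\int_{(1)}(2\pi)^{-2s}\Gamma(1+s)^2x^{-s}s^{-2}ds$.

Let $w_f=1/(4\pi\|f\|^2)\ll p^{-1+\varepsilon}$. Petersson's formula and Weil's bound [13] give
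$$\sum_{\chi_f=\chi}w_f\lambda_f(n)=\mathbf 1_{n=1}+O(n^{1/2+\varepsilon}p^{-3/2+\varepsilon}).$$
Hence $\sum w_fL_f'(1/2)=2L(1,\chi_k)\log p+O(1)$.

The strip $0\le x<1$, $y>1/Y$ covers $X_0(p)$ at most $O(1+Y/p)$ times. By Parseval's identity and duality, this gives the large sieve inequality
$$\sum_{\chi_f=\chi}w_f\Bigl|\sum_{n\le Y}c_n\lambda_f(n)\Bigr|^2\ll(1+Y/p)\sum_n|c_n|^2.$$
Hence $\sum w_f|L_f'(1/2)|^2\ll p^\varepsilon$. By the Cauchy–Schwarz inequality, the forms with $L_f'(1/2)\ge1$ have total weight $\gg p^{-\varepsilon}$, so there are $\gg p^{1-2\varepsilon}$ of them. ∎

### 7.2. A lower bound for the height

We now assume (II). Let $R$ generate the given subgroup of $E$, and put $P=(E,R)$.

**Lemma 7.2.** *If $E$ has no CM, then $h(P)\gg p^{1.49}$.*

*Proof.* Independently of $p$ and $E$, fix a prime $\ell\ge5$ that splits completely in $K$, and a prime $\mathfrak l\mid\ell$ at which $E_0$ has good reduction $\bar E_0$. This reduction is ordinary. Let $\pi\in\mathcal O_k$ be its Frobenius endomorphism, so that $\lambda^{12}(\mathrm{Frob}_{\mathfrak l})=\pi^{12}\bmod\mathfrak p$.

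If $E$ had potentially multiplicative reduction at $\mathfrak l$, this value would be $1$ or $\ell^{12}$, which is impossible for large $p$. So over a totally ramified extension of bounded degree, $E$ has good reduction $\bar E/\mathbf F_\ell$.

Modulo $\mathfrak p$, the number $\pi^{12}$ is a root of the Frobenius polynomial of $\bar E$ over $\mathbf F_{\ell^{12}}$. There are only finitely many possibilities for $\bar E$, so for large $p$ it is an actual root. By Tate's theorem, $\bar E_0$ and $\bar E$ are isogenous over $\mathbf F_{\ell^{12}}$. Since they are ordinary, there is a cyclic isogeny $\bar E_0\to\bar E$ of bounded degree $m$ prime to $\ell$. It maps $E_0[\mathfrak p]$ to $\langle R\rangle$, because both are the $\pi^{12}$-eigenlines of Frobenius and $\pi^{12}\not\equiv\bar\pi^{12}\pmod{\mathfrak p}$.

Thus, for some $\delta$, the point $P$ meets $C_{m,\delta}(y)$ at a place above $\mathfrak l$. We conjugate by $\mathrm{Gal}_K$ and use $\lambda^{12}=\lambda_0^{12}$. This shows that at *every* place above $\mathfrak l$, the point $P$ meets one of the divisors $C_{m,\delta\zeta}(y)$ with $\zeta^{12}=1$.

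The points involved are defined over extensions of $\mathbf Q_\ell$ of bounded ramification, so each of these local intersection numbers is $\gg1$. By (3.1) and Lemma 3.1, one of the curves $C=C_{m,\delta\zeta}$ satisfies
$$-\langle u_Cy,P\rangle\ge c-O\bigl(p^{-2}h(P)+p^{-1}\log p\bigr),$$
where $c>0$ depends only on $K$. By Proposition 5.1 with $M\asymp p^{1.49}$, the left side is at most $O(p^{-1.49}h(P)+p^{-0.02}\log p)$. ∎

### 7.3. Proofs of the theorems in the introduction

*Proof of Theorem 1.1.* Suppose that $E$ has no CM. Put $d=[K:\mathbf Q]$, and let $x_0\in X_0(p)(K)$ be the image of $P$.

*Step 1: a central curve.* We first move $E$ within its isogeny class, following Elkies [10]. Let $G_0\subset\mathrm{Gal}_k$ be the stabiliser of the class of $x_0$ under isogenies of degree prime to $p$. For each $\ell\ne p$, the group $G_0$ acts on the $\ell$-isogeny tree of this class. The orbit of $x_0$ spans a finite subtree, whose centre is a fixed vertex or a fixed edge.

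In each tree, choose the central vertex, or the end of the central edge nearest to $x_0$. These choices are fixed by $\mathrm{Gal}_K$. They define a curve that is $K$-isogenous to $E$ and has the same character $\lambda$, and we replace $E$ by this curve.

Let $n_*$ be the product of the primes whose central edges are reversed by some element of $G_0$. For $n\mid n_*$, let $P_n$ be the image of $P$ under the isogeny of degree $n$ that crosses the corresponding central edges. The $G_0$-conjugates of $P$ are then diamond translates of at most $d$ of the points $P_n$.

*Step 2: positivity.* Let $K_0=k(x_0)\subset K$, and let $\sigma_1,\dots,\sigma_s$ represent $\mathrm{Gal}_k/\mathrm{Gal}_{K_0}$. We claim that for each $f\in\mathcal F$, the least eigenvalue of the Hermitian matrix $(\varphi_f(\sigma_iP,\sigma_jP))_{i,j}$ is $\gg1$.

The matrix is block diagonal, with one block for each isogeny class. By Galois symmetry, it suffices to treat the class of $P$. Group the primes dividing $n_*$ according to which of the occurring $n$ they divide. This gives pairwise coprime integers $n_1,\dots,n_r>1$ with $r\le2^d$, such that each occurring $n$ is a product of some of them.

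The $\sigma_iP$ have distinct images in $X_0(p)$, and Hecke curves of coprime levels compose to Hecke curves. Up to conjugation by a diagonal unitary matrix, our block is therefore a principal submatrix of
$$\bigotimes_{i=1}^r\begin{pmatrix}1&\varphi_f(P,P_{n_i})\\ \overline{\varphi_f(P,P_{n_i})}&1\end{pmatrix}.$$
Since $|\varphi_f(P,P_{n_i})|\le\prod_{\ell\mid n_i}2\sqrt\ell/(\ell+1)\le2\sqrt2/3$, the claim follows.

*Step 3: the twisted trace.* The group $\mathrm{Gal}_{K_0}$ acts on $P$ through a character $\lambda'$ with values in $\mathbf F_p^\times/\{\pm1\}$, which extends $\lambda$.

Take a pair $(\chi_1,\psi_1)$ as in §7.1, and put $(\chi,\psi)=(\chi_1^{12d},\psi_1^{12d})$. The characters $(\chi_1\circ\lambda')^{12}$ and $\psi_1^{12}$ agree on $\mathrm{Gal}_K$, so $\chi\circ\lambda'=\psi$ on $\mathrm{Gal}_{K_0}$. In this way we obtain $\gg p$ characters $\chi$ with $\chi^2\ne1$, and we fix one $\psi$ for each. For $\chi_f=\chi$, we have
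$$P_{f,\psi}:=\sum_{i=1}^s\bar\psi(\sigma_i)\,\sigma_iP_f\in V_f^\psi.$$

By Lemma 7.2, $H=h(P)\ge p^{1.48}$. Theorem 2.1(a) and Step 2 show that $\|P_{f,\psi}\|^2\gg H/g$ for all but $O(p^{1.96})$ of these $f$.

*Step 4: the contradiction.* Proposition 7.1 provides $\gg p^{2-\varepsilon}$ of these $f$ for which $P_{f,\psi}$ is a multiple of $y_{f,\psi}$ and $\|y_{f,\psi}\|^2\gg p^{-2-\varepsilon}$. Hence
$$\sum_f|\langle y_{f,\psi},P_{f,\psi}\rangle|^2\gg p^{2-\varepsilon}\cdot p^{-2-\varepsilon}\cdot H/g\gg p^{-2-2\varepsilon}H.$$
On the other hand, the conjugates of $y$ over $k$ are CM points of type $(k,\mathfrak p)$. We expand both character sums and apply Theorem 2.1(b) to the boundedly many resulting pairs. This bounds the same sum by $O(p^{-2.002}H)$, which is a contradiction for large $p$.

Since $K$ contains only finitely many fields $k$, the theorem follows. ∎

*Proof of Theorem 1.2.* We may replace $K$ by its Galois closure. By Theorem 1.1, it remains to exclude case (I), for which we follow the argument of Mazur and Momose.

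Let $\mathfrak l$ be a prime of $K$ of prime norm $\ell$, with $5\le\ell\le p^{1/13}$. Potentially multiplicative reduction at $\mathfrak l$ would give $\ell^6\equiv1\pmod p$, which is impossible. So there is a Frobenius eigenvalue $\beta$, a quadratic integer of norm $\ell$, that reduces to an element of $\mathbf F_p$ and satisfies $\beta^{12}\equiv\ell^6$ modulo a prime above $p$.

The norm of $\beta^{12}-\ell^6$ is at most $4\ell^{12}<p$, so $\beta^{12}=\ell^6$. As $\ell\ge5$, this forces $\beta^2=-\ell$. Thus $-\ell$ is a square modulo $p$, and $\ell$ is not.

The non-trivial quadratic Hecke character $\nu(\mathfrak a)=\bigl(\frac{\mathrm N\mathfrak a}p\bigr)$ of $K$ therefore equals $-1$ at all these primes. With $x=p^{1/13}$, the prime ideal theorem gives
$$\sum_{\mathrm N\mathfrak l\le x}\nu(\mathfrak l)\log\mathrm N\mathfrak l=-x+o(x).$$
By [16, Theorem 17.1], there is an absolute constant $\vartheta\in(1/2,1)$ such that no Hecke $L$-function of a finite-order character, over any number field, vanishes for $\operatorname{Re}s>\vartheta$. The explicit formula then bounds the same sum by $O(x^\vartheta\log^2p)$. This is a contradiction for large $p$. ∎
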